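# Exponential Relaxation in the Ordered Phases of the Continuum Potts Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Proofs that a Gibbs sampler on Euclidean space relaxes quickly usually draw on one of two properties: (i) boundary conditions lose their influence at large distance; or (ii) the sampler preserves a partial order. In an ordered phase of a Potts model with three or more colours, both are absent. We prove that the birth-and-death sampler for the $q$-colour continuum Potts (Widom–Rowlinson) model nevertheless has a spectral gap in each of its ordered phases, for every $q$, every dimension $d\ge4$ and all large activities. This is the behaviour predicted by the droplet theory of Huse and Fisher. Monotonicity is replaced by mechanics. A law with small Dirichlet form is close to force balance, while every interface is under tension, so such a law can support no finite droplet or foam. An induction over scales turns this observation into exponential decay of correlations in time.

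## 1. INTRODUCTION

Rates of convergence for Gibbs samplers have mostly been obtained from (i) spatial mixing, meaning that a distant boundary condition has little effect, or (ii) monotonicity, which reduces the analysis to two extreme trajectories. Under strong forms of (i) the sampler has a spectral gap, both on lattices (Stroock and Zegarlinski, 1992; Martinelli and Olivieri, 1994) and in the continuum (Bertini et al., 2002). Recent work has enlarged the known range of fast mixing (Göbel et al., 2026; Yin and Khemani, 2026). Property (i) fails, however, as soon as several phases coexist.

Huse and Fisher (1987) described what to expect within one of the coexisting phases. A droplet of another phase with radius $R$ has probability about $\exp(-R^{d-1})$ and lives for a time of order $R^2$. Droplets therefore contribute about $\exp(-t^{(d-1)/2})$ to the autocorrelation at time $t$. This suggests stretched exponential decay in the plane and a spectral gap in higher dimensions, with $d=3$ as the marginal case.

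Rigorous work on this prediction has concentrated on the Ising model, which has property (ii). In the plane, Bodineau and Martinelli (2002) showed that the gap with plus boundary conditions tends to zero. Ganguly and Gheissari (2026), improving on Lubetzky et al. (2013), proved polynomial mixing and stretched exponential decay there. For $d\ge3$, Gheissari and Sinclair (2021) obtained the rate $\exp\{-c(\log t)^{1/(d-1)}\}$ in the plus phase. They raised the corresponding question for the Potts model and named its lack of monotonicity as a major obstacle.

A separate line of research concerns graphs on which the boundary of a droplet is comparable to its volume. Martinelli et al. (2004) proved a gap for the plus phase on trees, and Li and Sly (2026) study phase ordering for Ising and Potts dynamics on random regular graphs. In Euclidean space the force on a droplet vanishes as the droplet grows, so this mechanism is unavailable.

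The present paper proves the predicted gap for the continuum Potts model, with any number of colours, in every dimension above the marginal one. We know of no earlier proof of a gap at phase coexistence for a non-monotone Euclidean model. In comparison with Gheissari and Sinclair (2021), we obtain an exponential rate and need no monotonicity. On the other hand, we require $d\ge4$, large activity and a continuum model.

Several ingredients are classical. The stress tensor is that of Irving and Kirkwood (1950), and testing it against a radial field imitates the monotonicity arguments of Allard (1972) and Brakke (1978). We also use the displacement convexity of McCann (1997), the exponential weights of Davies (1987), sparse hierarchies in the manner of Gács (2001), and the exchange argument of van den Berg (1993).

Section 2 defines the model and the sampler. Section 3 introduces a hierarchy of defects and the stress tensor. Section 4 states the results, and Section 5 discusses their limitations. All proofs are in the Appendix.

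## 2. NOTATION AND DEFINITIONS

### 2.1 Preliminaries

Fix $d\ge4$ and $q\ge2$. Constants $c,C>0$ depend only on $d$ and $q$. The activity $z$ is large, and $o(1)$ tends to zero as $z\to\infty$, uniformly in all scales, domains and functions. We write $B(y,r)$ for a closed ball, $\langle y\rangle=(1+|y|^2)^{1/2}$ and $[x]_0^1=\min\{1,\max\{0,x\}\}$.

A configuration $\omega=(\omega^1,\dots,\omega^q)$ consists of a locally finite set of particles of each colour in $\mathbb R^d$. It is *admissible* if particles of different colours are at distance at least 1. The region free for colour $k$ is
$$F^k=\{x:\operatorname{dist}(x,\omega^l)\ge1\text{ for all }l\ne k\}.$$

For a ball $\Lambda$, take independent Poisson processes of intensity $z$, on $\mathbb R^d$ for colour $i$ and on $\Lambda$ for each other colour. Condition them to be admissible, and call the resulting law $\mu^i_\Lambda$. As $\Lambda\uparrow\mathbb R^d$ these laws converge locally to a translation invariant law $\mu^i$, the *$i$th ordered phase*. For large $z$ the $q$ phases are distinct (Ruelle, 1971; Chayes et al., 1995; Georgii and Häggström, 1996). Both facts also follow from Lemmas 1 and 2.

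### 2.2 The sampler

**Birth-and-death sampler.**

1. Particles of each colour are proposed at rate $z$ per unit volume. Each proposal carries an independent exponential lifetime of mean 1.
2. A proposal of colour $k$ is accepted if its position lies in $F^k$.
3. A particle is removed when its lifetime ends. Initial particles also have exponential lifetimes.

The sampler is reversible for $\mu^i$. It is reversible for $\mu^i_\Lambda$ if proposals of colours other than $i$ outside $\Lambda$ are discarded. Write $P_t$ for its semigroup. For either measure $\mu$, its Dirichlet form is $\mathcal E=\mathcal E_{\mathbb R^d}$, where
$$\mathcal E_A(f)=\mu\Big[\sum_{x\in\omega\cap A}\{f(\omega)-f(\omega-x)\}^2\Big].$$

A *lineage* is a sequence of particles, each born within distance 1 of its predecessor and during the predecessor's lifetime. The expected number of lineages of $n$ proposals, born in $[0,t]$ and starting in a ball of radius $r\ge1$, is at most $Cr^d(Czt)^n/n!$. Hence
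$$\Pr(\text{such a lineage exists})\le Cr^de^{-n}\qquad\text{if }n\ge Czt. \tag{1}$$
Differences between trajectories with the same proposals travel only along lineages. Thus the infinite-volume sampler is well defined and is the local limit of the finite-volume samplers.

## 3. DEFECTS AND STRESS

### 3.1 A hierarchy of defects

Partition space into congruent cubes of diameter $1/4$, called *cells*. A cell is *$i$-full* if it contains at least $m=c_0z$ particles of colour $i$, where $c_0$ is fixed in Lemma 1. Touching full cells have the same colour. Let $\mathcal B_0$ be the set of centres of cells that are not full, and let $\mathcal D$ be its 10-neighbourhood. Put
$$K=100d,\quad \rho_0=\lceil z\rceil^4,\quad \rho_{j+1}=\rho_j^K,\quad T_j=\rho_j^{1/4},\quad \varepsilon_j=\exp(-\rho_j^{1/(8K)}).$$

Call a set *$j$-separated* if its points are at mutual distance at least $100\rho_j$. Define recursively
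$$\delta_j(y)=\Big[2-\max_\Sigma\Big\{\frac1{\rho_j}\sum_{x\in\Sigma}\Big[\frac{|x-y|}{\rho_j}-50\Big]_0^1-\frac{\operatorname{diam}(\Sigma\cup\{y\})}{\rho_{j+1}}\Big\}\Big]_0^1,$$
$$\mathcal B_{j+1}=\{x\in\mathcal B_j:\delta_j(x)=0\}.$$
The maximum is over $j$-separated sets $\Sigma\subset\mathcal B_j$ with at most $20\rho_j$ points. Thus $\delta_j(y)$ is a soft indicator that there are few defects of level $j$ around $y$.

If $\delta_j(y)<1$, a maximizing set has more than $\rho_j$ points and lies in $B(y,19\rho_{j+1})$. By induction, the event $x\in\mathcal B_j$ is determined by the particles in $B(x,25\rho_j)$, and $\delta_j(y)$ by those in $B(y,25\rho_{j+1})\setminus B(y,24\rho_j)$. Only boundedly many points of $\Sigma$ lie within $51\rho_j$ of a given point, so
$$|\delta_j(y)-\delta_j(y')|\le\frac C{\rho_j}\min\Big\{1,\frac{|y-y'|}{\rho_j}\Big\}+\frac{|y-y'|}{\rho_{j+1}}. \tag{2}$$

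A configuration is *0-pure of colour $i$ at $y$* if all cells centred in $B(y,\rho_0)$ are $i$-full. It is *$(j+1)$-pure of colour $i$ at $y$* if the points of $B(y,0.9\rho_{j+1})$ at which it is not $j$-pure of colour $i$ can be covered by $\rho_j^{3d}$ unit cubes. Purity at level $j$ is determined by the particles in $B(y,2\rho_j)$.

### 3.2 The stress tensor

A *rod* $(x,\theta)\in\mathbb R^d\times S^{d-1}$ is the unit segment from $x$ to $x+\theta$. For colours $k\neq l$, define
$$\pi^{kl}(H)=\sum_{x\in\omega^k}\int H(x,\theta)\,1\{x+\theta\in F^l\}\,d\theta .$$
Let $\check\pi^{kl}$ be the image of $\pi^{lk}$ under the reversal $(x,\theta)\mapsto(x+\theta,-\theta)$. Both measures describe rods from colour $k$ to colour $l$, anchored at a particle at opposite ends.

For a rod counted by $\pi^{kl}$ and $0<s<1$, the particle $x$ is the unique nearest particle of its colour to $x+s\theta$. Polar coordinates therefore give
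$$\text{the image of }\pi^{kl}\otimes s^{d-1}ds\text{ under }(x,\theta,s)\mapsto x+s\theta\text{ is at most Lebesgue measure.} \tag{3}$$
In particular $\pi^{kl}$ is locally bounded, uniformly in $z$ and $\omega$.

Fix a smooth radial probability density $\kappa$ supported in $B(0,1)$. Let $\operatorname{gap}$ and $\operatorname{vac}$ be the convolutions of $\kappa$ with the indicators of $(\bigcup_kF^k)^c$ and $\bigcap_kF^k$, respectively. Set
$$M(y)=\frac12\sum_{k\ne l}\int\!\!\int_0^1\kappa(x+s\theta-y)\,\theta\otimes\theta\,ds\,d\pi^{kl},$$
$$S(y)=\{(q-1)\operatorname{vac}(y)-\operatorname{gap}(y)\}I+M(y).$$
These functions are bounded by $C$ and vanish off $\mathcal D$. By symmetry, $p=\mu^i(S(y))$ depends on neither $i$ nor $y$. Lemma 1 gives $|p|\le e^{-cz}$, so
$$|S(y)-p|\le Ce_y,\qquad\text{where } e_y=1_{\mathcal D}(y)+\varepsilon_0 .$$

## 4. RELAXATION IN AN ORDERED PHASE

Our main result is the following.

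***Result 1.** Let $d\ge4$ and $q\ge2$. There is $z_0(d,q)$ such that, for all $z\ge z_0$, every colour $i$, all $f\in L^2(\mu^i)$ and all $t\ge0$,*
$$\operatorname{Var}_{\mu^i}(P_tf)\le e^{-2t/z}\operatorname{Var}_{\mu^i}(f).$$
*In particular, $\operatorname{Var}_{\mu^i}(f)\le z\,\mathcal E(f)$ for all bounded local $f$.*

The proof alternates between a coupling statement and a functional inequality. To state the first, supplement the proposals with a *cloud*: at time 0, an independent Poisson process of intensity $2z$ of each colour, with exponential lifetimes.

An admissible trajectory is *driven in $B$* if its initial particles in $B$ belong to the cloud and it follows the sampler's rules in $B$. Outside $B$ it is arbitrary. Let $\mathcal G_j(y)$ be the event that any two trajectories driven in $B(y,\rho_j)$, both initially $j$-pure of the same colour at $y$, agree in $B(y,\rho_j/2)$ at time $T_j$. This event depends only on the cloud and the proposals in $B(y,\rho_j)$.

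***Result 2.** For $z\ge z_0$ and every $j\ge0$, the following hold.*

*$(G_j)$ For every $y$, $\Pr(\mathcal G_j(y)^c)\le\varepsilon_j$.*

*$(H_j)$ Let $\mu=\mu^i_\Lambda$, where $\Lambda$ contains the ball of radius $\rho_{j+2}$ about the centre of a given cell. If $f$ is local, $\mu(f^2)=1$ and $\|f\|_\infty\le e^{\rho_{j+1}}$, then*
$$\mu\big(f^2\,1\{\text{the cell is not }i\text{-full}\}\big)\le\tfrac18+z^{3/4}\mathcal E(f).$$

Theorem 1 of the Appendix derives $(H_J)$ from $(G_0),\dots,(G_J)$, and Theorem 2 derives $(G_{j+1})$ from $(H_j)$.

The main use of $d\ge4$ is in Theorem 1, where the stress is tested against the field $y\langle y\rangle^{-5/2}$. The exponent must exceed 2 for the error in force balance to be absorbed. It must be smaller than $d-1$ for interfacial tension to contribute with a definite sign.

## 5. CONCLUSION

We have shown that the ordered phases of the continuum Potts model relax exponentially fast when $d\ge4$ and the activity is large. The argument treats simple droplets and foams of many colours in the same way.

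It has three limitations. The marginal dimension $d=3$ is not covered, since no exponent lies strictly between 2 and $d-1$. Lattice models are not covered, since force balance comes from continuous translations. Finally, Result 1 concerns infinite volume, and we make no claim about relaxation near a wall. We have not tried to optimize the bound $1/z$ on the gap.

# *Appendix*

## A.1 Equilibrium estimates

Under $\mu^i_\Lambda$, call particles of colours other than $i$ *foreign*. Their *halo* is the union of the closed unit balls about them.

**Lemma 1.** *(a) Any $n$ given cells are all non-full with probability at most $e^{-czn}$.*

*(b) The outer boundary of a component of the halo is connected and lies within distance 2 of $\mathcal B_0$. For $r\ge3$, a component of diameter at least $r$ meets $B(y,r+2)$ with probability at most $e^{-czr}$.*

*(c) Let $r\ge3$ and $\Lambda,\Lambda'\supset B(y,3r)$. There is a map preserving $\mu^i_\Lambda\otimes\mu^i_{\Lambda'}$ that changes nothing outside $B(y,4r)$ and, except with probability $e^{-czr}$, exchanges the two configurations in $B(y,r)$.*

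**Proof.** (a) Join particles at distance less than 1 and forget the colours. The resulting law has density proportional to $q^{\#\{\text{components contained in }\Lambda\}}$ with respect to a Poisson process. Adding a point lowers the exponent by at most a constant $n_d$. By Mecke's formula, the number $N$ of particles in a bounded set $A$ satisfies
$$\tfrac{d}{ds}E(s^N)\ge zq^{-n_d}|A|\,E(s^N).$$
Hence $E(2^{-N})\le\exp(-zq^{-n_d}|A|/2)$. Let $c_0$ be $q^{-n_d}/4$ times the volume of a cell, and apply Markov's inequality.

(b) The outer boundary of a compact connected subset of $\mathbb R^d$ is connected, by unicoherence, and has the same diameter as the set. A point $x$ on it is at distance exactly 1 from the foreign particles. If all cells meeting $B(x,1)$ were full, they would share a foreign colour, which is impossible for the cell of $x$.

A component of diameter $s$ therefore gives a sequence of at least $cs$ distinct non-full cells, with consecutive cells at bounded distance. Summing (a) over such sequences and over dyadic $s\ge r$ proves the bound. The same proof applies to the joint halo of two independent samples.

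(c) Reveal the foreign particles of both samples in those components of the joint halo that contain a particle outside $B(y,3r)$. Let $U$ be the set of points of this ball at distance more than 2 from all revealed particles. Consider the foreign particles in $U$ together with the particles of colour $i$ within distance 1 of $U$. They have the same conditional law in both samples and are conditionally independent of the rest. Exchange them. By (b), $U\supset B(y,r)$ except with probability $e^{-czr}$. ∎

Partition space into *$j$-cubes* of diameter $\rho_j$. A 0-cube is *marked* if it meets $\mathcal D$. For $j\ge1$, a $j$-cube is marked if it contains a point where $\delta_{j-1}<1$. Every point of $\mathcal B_j$ lies in a marked $j$-cube.

**Lemma 2.** *(a) If $\mathcal B_j\cap B(y,\rho_j)=\emptyset$, the configuration is $j$-pure at $y$. If $\delta_j(y)>0$, it is $(j+1)$-pure at every point of $B(y,3\rho_{j+1})$.*

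*(b) Under $\mu^i_\Lambda$, any $n$ given $j$-cubes at mutual distance at least $50\rho_j$ are all marked with probability at most $\varepsilon_j^{2n}$.*

*(c) With $\mu^i_\Lambda$-probability at least $1-\varepsilon_j$, the set $\mathcal B_j$ misses $B(y,\rho_{j+1})$ and the configuration is $j$-pure of colour $i$ at $y$.*

**Proof.** (a) By induction, a configuration cannot be $j$-pure of different colours at two points within distance 1, since the two non-exceptional sets overlap.

The first assertion is clear for $j=0$. Assume it at level $j$. We claim that the configuration is $(j+1)$-pure at $y$ whenever all $j$-separated subsets of $\mathcal B_j\cap B(y,\rho_{j+1})$ have at most $11\rho_j$ points.

Indeed, the $\rho_j$-neighbourhood of this set is then covered by $11\rho_j$ balls of radius $101\rho_j$. Let $W$ be the product of the $d$ coordinate projections of their union. It is covered by $C\rho_j^{2d}$ unit cubes. The configuration is $j$-pure throughout $B(y,0.95\rho_{j+1})\setminus W$. Moving along coordinate hyperplanes that miss $W$ joins any two points of $B(y,0.9\rho_{j+1})\setminus W$ within this set. These points therefore have one colour, which proves the claim.

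If $\delta_j(y)>0$, a $j$-separated subset of $\mathcal B_j\cap B(y,4\rho_{j+1})$ has at most $11\rho_j$ points, by the definition of $\delta_j$. The claim gives the second assertion. If $\mathcal B_{j+1}$ misses $B(y,\rho_{j+1})$, then either $\mathcal B_j$ misses this ball or $\delta_j>0$ at one of its points. In both cases the first assertion follows at level $j+1$.

(b) For $j=0$, use Lemma 1(a). A marked $(j+1)$-cube has $\rho_j$ marked $j$-cubes, at mutual distance at least $50\rho_j$, within distance $20\rho_{j+1}$. A union bound gives probability at most $(C\rho_{j+1}^d\varepsilon_j^2)^{n\rho_j}\le e^{-n\rho_j}\le\varepsilon_{j+1}^{2n}$.

(c) By (b), with probability at least $1-\varepsilon_j$ the set $\mathcal B_{j'}$ misses $B(y,\rho_{j'+1})$ for all $j'\ge j$. The configuration is then $j'$-pure of a single colour throughout $B(y,0.9\rho_{j'+1})$, and this is also its colour at level $j'+1$. For large $j'$ the ball reaches far outside $\Lambda$, so the colour is $i$. ∎

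By Lemma 1(c), these bounds also hold under $\mu^i$.

## A.2 Force balance and tension

In Sections A.2–A.4, fix $\mu=\mu^1_\Lambda$ and a bounded local $f$ with $\mu(f^2)=1$. Write
$$\nu=f^2\mu,\qquad D_A=\mathcal E_A(f),\qquad D_y=D_{B(y,20)},\qquad D=\mathcal E(f).$$

Given everything else, the particles of colour $l$ in $A\subset\Lambda$ form a Poisson process on $A\cap F^l$. Denote this conditional expectation by a bar. The Poisson Poincaré inequality (Last and Penrose, 2017, Theorem 18.7) states that $\mu((f-\bar f)^2)\le D_A$. Since $f^2\le2\bar f^2+2(f-\bar f)^2$,
$$\nu(g)\le2\nu(\bar g)+2\|g\|_\infty D_A\qquad(g\ge0). \tag{4}$$

Throughout this section, $B(y,20)\subset\Lambda$, and $h\in[0,1]$ is a function of the particles outside $B(y,20)$.

Fix $k\ne l$, and set $a(x)=\int1\{x+\theta\in F^l\}\,d\theta$ and $b(x)=|F^l\cap B(x,1)|$. We first show that
$$z\int_{B(y,4)}a(x)^2e^{-zb(x)}\,dx\le Cz^{-1/5}e_y. \tag{5}$$
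If $y\notin\mathcal D$, then either $a=0$ or $b=|B(0,1)|$ throughout $B(y,4)$, and (5) is clear.

In general, let $a_r(x)=\int1\{x+r\theta\in F^l\cap B(y,5)\}\,d\theta$. The Fourier transform of surface measure and its derivatives are $O(\langle\xi\rangle^{-3/2})$, because $d\ge4$. By Plancherel's theorem,
$$\|a_1-2a_{1-s}+a_{1-2s}\|_2\le Cs^{3/2}\qquad(0<s\le1/4).$$
Average over $s\in[0,s_0]$. The averages of $a_{1-s}$ and $a_{1-2s}$ are at most $Cb/s_0$. The left side of (5) is thus at most $C(zs_0^3+z^{-1}s_0^{-2})$. Take $s_0=z^{-2/5}$.

For a function $H(x,\theta,\omega)$, write $\pi^{kl}[H]$ and $\check\pi^{kl}[H]$ for the integrals in which $H$ is evaluated with the anchoring particle removed.

**Lemma 3 (balance).** *If $|H|\le h\,1\{x\in B(y,3)\}$, then*
$$\big|\nu(\pi^{kl}[H]-\check\pi^{kl}[H])\big|\le C\sqrt z\,D_y+Cz^{-1/2}\nu(h^2e_y).$$

**Proof.** Write $x^k$ for a particle of colour $k$ at $x$. Mecke's formula gives
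$$\nu(\pi^{kl}[H])=z\iint\mu\big[f(\omega+x^k)^2\,H\,1\{x\in F^k,\ x+\theta\in F^l\}\big]\,d\theta\,dx .$$
The same formula holds for $\check\pi^{kl}$ with $f(\omega+(x+\theta)^l)^2$. We compare each with the integral containing $f(\omega)^2$, and by symmetry treat only the first.

By Cauchy–Schwarz, the difference is at most $CD_y+2\{D_y\,\nu(h^2Q)\}^{1/2}$, where
$$Q=z\int_{B(y,4)\cap F^k}a(x)^2dx\le Cz.$$
Resample colour $l$ in $B(y,5)$. Then $x\in F^k$ has conditional probability at most $e^{-zb(x)}$. So (4) and (5) give $\nu(h^2Q)\le C\nu(h^2e_y)+CzD_y$. The lemma follows from $2\sqrt{uv}\le\sqrt z\,u+v/\sqrt z$. ∎

**Lemma 4 (tension).** *For every $\eta>0$ and all $z\ge z_0(d,q,\eta)$,*
$$\nu\big(h\{\operatorname{tr}M(y)-\operatorname{gap}(y)\}\big)\le\eta\,\nu(he_y)+z^{2/3}D_y .$$

**Proof.** Suppose this fails along a sequence with $z\to\infty$, and translate $y$ to a fixed point. Put $\mathfrak m=\nu(he_y)$. Since $\operatorname{tr}M\le C1_{\mathcal D}$, we have $z^{2/3}D_y\le C\mathfrak m$. The error in Lemma 3 is therefore $o(\mathfrak m)$.

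*Exposed caps are small.* Apply Lemma 3 to $H=h\,a(x)1\{x\in B(y,3)\}$. The variable $\check\pi^{kl}[H]$ is bounded. By Mecke's formula, its average over colour $l$ in $B(y,5)$ is at most $h$ times the left side of (5). With (4), this gives
$$\nu\Big(h\sum_{x\in\omega^k\cap B(y,3)}a(x)^2\Big)=o(\mathfrak m). \tag{6}$$

*Passage to the limit.* Let $u=(u^1,\dots,u^q)$, where $u^k=\min\{2,\operatorname{dist}(\cdot,\omega^k)\}$ on $B(y,3)$. Restrict all rod measures to rods whose midpoint lies in the interior of $B(y,2)$. With the uniform and vague topologies, $(u,\pi)$ ranges over a relatively compact set. Let $\mathbb Q$ be a subsequential limit of its law under the subprobability measure $h1_{\mathcal D}(y)\nu/\mathfrak m$.

The gap region is the set where at least two of the $u^k$ are less than 1. So $\operatorname{gap}(y)$ is lower semicontinuous in $u$, and
$$\mathbb Q\big(\operatorname{tr}M(y)-\operatorname{gap}(y)\big)\ge\eta. \tag{7}$$

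Take $H=h\,G(u)\,g(x,\theta)$, with $G$ Lipschitz and $g$ continuous of compact support. Removing a particle $x$ changes $u$ by at most $\min\{2,\operatorname{dist}(x,\omega^k-x)\}$. At most $C\epsilon^{-d}$ particles in $B(y,3)$ have this distance above $\epsilon$. Hence the effect of the removals on $\pi^{kl}[H]$ is at most a constant times
$$h\Big\{\epsilon1_{\mathcal D}(y)+\epsilon^{-d/2}\Big(\sum_{x\in\omega^k\cap B(y,3)} a(x)^2\Big)^{1/2}\Big\}.$$
The sum vanishes when $y\notin\mathcal D$. By (6) and Cauchy–Schwarz, the effect has $\nu$-mean $o(\mathfrak m)$, since $\epsilon$ is arbitrary. The same holds for $\check\pi^{kl}$.

Lemma 3 now shows that $\pi^{kl}$ and $\check\pi^{kl}$ have the same conditional mean given $u$ under $\mathbb Q$. Call it $\sigma^{kl}$.

*Rods do not overfill the gap.* Fix $u$. Along $\sigma^{kl}$-almost every rod, $u^k(x+s\theta)=s$ and $u^l(x+s\theta)=1-s$. Moreover, $\sigma^{kl}$ satisfies (3) both with the weight $s^{d-1}$ and with the weight $(1-s)^{d-1}$. These properties survive limits and averaging.

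Let $1/\epsilon$ be an integer larger than 1, and let $\lambda_r$ be the image of $\sigma^{kl}\otimes ds|_{(r,r+\epsilon)}$ under $x+s\theta$. Both $\lambda_0$ and $\lambda_{1-\epsilon}$ have density at most $(1-\epsilon)^{1-d}$. Sliding by $1-\epsilon$ along the rods is an optimal coupling between them for the quadratic cost, because the 1-Lipschitz function $u^k$ increases by exactly that amount. The measures $\lambda_r$ are its displacement interpolants.

By McCann (1997), the density of an interpolant is bounded by the larger of the suprema of the two end densities. The measures $\lambda_0,\lambda_\epsilon,\lambda_{2\epsilon},\dots$ are carried by the disjoint sets $\{r<u^k<r+\epsilon\}$. Summing them and letting $\epsilon\to0$, we find that the image of $\sigma^{kl}\otimes ds$ has density at most 1. It is carried by the gap region.

Finally, rods for different unordered pairs of colours have disjoint interiors. Indeed, the $u^k$ are truncated distances to closed sets at mutual distance at least 1. Let $x_*$ be interior to a rod with ends $x,x'$, where $|x_*-x|\le|x_*-x'|$. A point $x''$ of a third colour with $|x_*-x''|\le|x_*-x'|$ would satisfy
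$$1\le|x-x''|\le|x-x_*|+|x_*-x''|\le1.$$
This forces $x''=x'$, which is impossible. So the colours of the rod are the two colours nearest to $x_*$.

It follows that the conditional mean of $\operatorname{tr}M(y)$ is at most $\operatorname{gap}(y)$, contradicting (7). ∎

**Lemma 5.** *We have*
$$\nu(h1_{\mathcal D}(y))\le C\nu\Big(h\int_{B(y,12)}\operatorname{gap}\Big)+\varepsilon_0\nu(h)+CD_y,\qquad \nu(h\operatorname{vac}(y))\le Cz^{-1/2}\nu(he_y)+CD_y .$$

**Proof.** Call a cell $A$ *starved* if, for some $k$, $|A\cap F^k|\ge z^{-1/2}$ and $A$ has fewer than $z|A\cap F^k|/2$ particles of colour $k$. By (4), $\nu(h1\{A\text{ starved}\})\le e^{-c\sqrt z}\nu(h)+CD_y$ for each cell in $B(y,12)$.

In a cell that is not starved, at most one colour has free volume $z^{-1/2}$ or more. If the cell is also non-full, this volume is less than half of the cell, so a third of the cell lies in the gap region. If an unstarved cell meets $\bigcap_kF^k$, it is empty, so its intersection with that set has volume less than $z^{-1/2}$. Both bounds follow. ∎

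## A.3 Screening by a clean neighbourhood

Assume $(G_j)$. For a possibly inadmissible configuration $\omega$, consider the probability that $\mathcal G_j(y)$ fails when the cloud consists of $\omega$ and independent Poisson processes of intensity $z$. Let $\Psi_{j,y}(\omega)$ be this probability plus $\varepsilon_j$. It is an increasing function of the particles in $B(y,\rho_j)$, and its mean under Poisson processes of intensity $z$ is at most $2\varepsilon_j$.

Apply (4) to the $q$ colours in turn, each time enlarging the resampled colour to a full Poisson process. If $0\le h\le\beta$ depends only on particles outside $B(y,\rho_j)\subset\Lambda$, this gives
$$\nu(h\Psi_{j,y})\le C\varepsilon_j\nu(h)+C\beta D_{B(y,\rho_j)}. \tag{8}$$

The conditional intensities of $\mu^i_{\Lambda'}$ are at most $z$, so it can be realized as a subset of Poisson processes of intensity $z$ (Georgii and Küneth, 1997). Use this for the second half of the cloud, apply Lemma 2(c), and let $\Lambda'\uparrow\mathbb R^d$. We obtain the following property.

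> **(R)** Let $\omega$ be $j$-pure of colour $i$ at $y$. Run the sampler from $\omega$ for time $T_j$ in a ball containing $B(y,\rho_j)$, with the outside frozen. The resulting law in $B(y,\rho_j/2)$ is within $\Psi_{j,y}(\omega)$ of $\mu^i$ in total variation.

**Lemma 6.** *Assume $(G_j)$ and $(G_{j+1})$. Let $B'=B(y,5\rho_{j+1})\subset\Lambda$, and let $0\le h\le\beta$ depend only on particles outside $B'$.*

*(a) If an event $E$ is determined in $B(y,\rho_{j+1}/2)$ and $\mu^i(E)\le\epsilon$ for all $i$, then*
$$\nu(h1\{\delta_j(y)>0\}1_E)\le C(\epsilon+\varepsilon_j)\nu(h)+C\beta T_{j+1}D_{B'} .$$

*(b) Let $g$ be a matrix-valued function of the particles outside $B(y,\rho_j)$, with $|g|\le h1\{\delta_j(y)>0\}$. Then $Z=g:(S(y)-p)$ satisfies*
$$|\nu(Z)|\le C\varepsilon_j\nu(h)+\beta^{-1}\nu(Z^2)+C\beta T_{j+1}D_{B'} .$$

**Proof.** Let $P$ be the kernel of the sampler run for time $T$ in a ball $B$, with the outside frozen. The pair $(\omega,\omega')$ with law $\mu(d\omega)P(\omega,d\omega')$ is exchangeable. With $f'=f(\omega')$, the spectral theorem gives $E(f-f')^2\le2TD_B$.

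(a) Take $B=B'$ and $T=T_{j+1}$. Let $A=\{\delta_j(y)>0\}$, and let $A'$ be the event of $(j+1)$-purity at $y$. Split according to whether $\omega'\in A'$, and use exchangeability:
$$\nu(h1_A1_E)\le\nu(h1_AP1_{A'^c})+2\nu(h1_{A'}P1_E)+4\beta TD_B .$$
On $A'$, property (R) gives $P1_E\le\Psi_{j+1,y}+\epsilon$.

On $A$, Lemma 2(a) allows us to apply (R) at every point of $B(y,\rho_{j+1})$. Cover this ball by boundedly many balls $B(y',\rho_{j+1}/4)$. If $A'$ fails, then $\mathcal B_j$ meets one of them. By Lemma 2(c), $P1_{A'^c}\le\sum_{y'}(\Psi_{j+1,y'}+\varepsilon_j)$ on $A$. Now use (8).

(b) Take $B=B(y,\rho_j)$ and $T=T_j$. Exchangeability gives
$$|\nu(Z)-\nu(PZ)|=|E\{(f^2-f'^2)Z(\omega)\}|\le\beta^{-1}\nu(Z^2)+C\beta TD_B .$$
Here $PZ=g:P(S(y)-p)$. Let $E$ be the event that the configuration is not $j$-pure at $y$. By (R), $|PZ|\le C|g|(\Psi_{j,y}+1_E)$. Apply (8), part (a) and Lemma 2(c). ∎

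## A.4 The functional inequality

**Theorem 1.** *For every $J\ge0$, the statements $(G_0),\dots,(G_J)$ imply $(H_J)$.*

**Proof.** Take $i=1$ and put the origin at the centre of the cell. Set
$$R=\rho_{J+2}/4,\qquad w(y)=\langle y\rangle^{-5/2},\qquad v(y)=w(y)y,\qquad \alpha_j(y)=\big[|y|/\rho_{j+2}-1\big]_0^1 .$$
Define random weights
$$\varphi=\prod_j\rho_{j+4}^{-\alpha_j\delta_j},\qquad \psi=\prod_j\rho_{j+4}^{-\alpha_{j+3}\delta_j},\qquad \chi=\varphi/\psi .$$
They take values in $(0,1]$, and only levels $j<J$ contribute on $B(0,3R)$. By (2), their logarithms are 1-Lipschitz in $y$. Their values at $y$ do not depend on the particles in $B(y,24\rho_0)$. Also $\psi\ge\langle y\rangle^{-2/K}$, so
$$\langle y\rangle^{-3}\chi^2\le\langle y\rangle^{-2/5}w\varphi. \tag{9}$$
We shall bound
$$\mathcal J=\int_{B(0,R)}w(y)\,\nu(\varphi(y)e_y)\,dy .$$

*Step 1: the outer shell is negligible.* We claim that
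$$\int_{R\le|y|\le3R}\langle y\rangle^{-3/2}\nu(\chi e_y)\,dy=o(1). \tag{10}$$
In this shell and outside marked $J$-cubes, $\chi e_y$ is at most $\varepsilon_0$ if $J=0$, and at most $2/\rho_{J+3}$ otherwise. By Lemma 2(b), the number of marked $J$-cubes meeting $B(0,3R)$ exceeds $Cn$ with $\mu$-probability at most $e^{-n}$. Since $f^2\le e^{2\rho_{J+1}}$, its $\nu$-mean is at most $C\rho_{J+1}$. These cubes contribute at most $CR^{-3/2}\rho_J^d\rho_{J+1}=o(1)$.

*Step 2: the weight is concentrated near defects.* We claim that
$$\int_{B(0,R)}w\,\nu(\varphi)\le z^C(\mathcal J+1). \tag{11}$$
Fix $y$, and let $j$ be the least level with $\alpha_j(y)>0$ and $\delta_j(y)<1$. If there is none, then either $|y|\le2\rho_2$ or $\varphi(y)\le(|y|/2)^{-K}$. Such points contribute at most $z^C$.

Otherwise, choose $x$ in a maximizing set for $\delta_j(y)$. Then $x\in\mathcal B_j$, so $\delta_{j'}(x)=0$ for $j'<j$, whereas $\alpha_{j'}(y)=\delta_{j'}(y)=1$ at those levels. Using the same set at $x$ gives $\delta_j(x)\le\delta_j(y)+C/\rho_j$. Higher levels are compared by (2), and the functions $\alpha_{j'}$ vary negligibly between $x$ and $y$. Hence
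$$\varphi(y)\le C\gamma_j\varphi(x),\qquad\text{where }\gamma_0=1\text{ and }\gamma_j=1/\rho_{j+3}\text{ for }j\ge1.$$
Since $B(x,1)\subset\mathcal D$ and $|x-y|\le19\rho_{j+1}\le|y|/2$,
$$w(y)\varphi(y)\le C\gamma_j\int_{B(y,20\rho_{j+1})}w\varphi1_{\mathcal D}.$$
Integrate in $y$, sum over $j<J$ and use (10). This proves (11).

*Step 3: the virial identity.* Let $\zeta$ be a $1/R$-Lipschitz cutoff, equal to 1 on $B(0,R)$ and to 0 outside $B(0,2R)$. Put
$$X=\chi\zeta v,\qquad V=\kappa*X,\qquad H_V(x,\theta)=\tfrac12\{V(x)+V(x+\theta)\}\cdot\theta .$$
The divergence theorem gives
$$\int_{F^l}\operatorname{div}V=-\sum_{k\ne l}\pi^{kl}\big(V(x+\theta)\cdot\theta\big).$$
A point in two of the free regions lies in all of them. Thus $\sum_l1_{F^l}-1$ equals $q-1$ on $\bigcap_lF^l$, equals $-1$ on the gap region, and vanishes elsewhere. Also $\int\nabla X=0$, and $H_V$ is odd under reversal. Therefore, for every configuration,
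$$\int\nabla X:(S-p)\,dy=-\sum_{k\ne l}\pi^{kl}(H_V)=-\frac12\sum_{k\ne l}(\pi^{kl}-\check\pi^{kl})(H_V).$$

Write $H_V=\int\kappa(x-y)H_V\,dy$. The integrand is bounded by $C\langle y\rangle^{-3/2}\chi(y)$ and does not depend on particles in $B(y,20)$. Lemma 3, (9) and (10) give
$$\Big|\int_{B(0,R)}\nu\big(\nabla X:(S-p)\big)\Big|\le C\sqrt z\,D+o(1)(\mathcal J+1). \tag{12}$$

*Step 4: the screened terms.* On $B(0,R)$,
$$\nabla X=\varphi\nabla v+\chi(1-\psi)\nabla v+v\otimes\nabla\chi .$$
Expand the last two terms by level:
$$1-\psi=\sum_j\big(1-\rho_{j+4}^{-\alpha_{j+3}\delta_j}\big)\prod_{j'>j}\rho_{j'+4}^{-\alpha_{j'+3}\delta_{j'}},\qquad \nabla\chi=-\chi\sum_j(\log\rho_{j+4})\nabla\{(\alpha_j-\alpha_{j+3})\delta_j\}.$$
Each term of level $j$ vanishes unless $\delta_j(y)>0$ and $|y|\ge\rho_{j+2}$. Let $\varphi_{>j}$ be the product of the factors of $\varphi$ above level $j$. It depends only on particles outside $B(y,5\rho_{j+1})$, and $\varphi_{>j}\le\rho_{j+4}^2\varphi$. We apply Lemma 6 with $\beta=C\langle y\rangle^{-1/4}$.

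Where a term of the first sum is nonzero, $\chi$ has no factor below level $j$. Lemma 6(b) applies directly, with $h=Cw\varphi_{>j}$.

Where a term of the second sum is nonzero, we have $|y|\le2\rho_{j+5}$, and $\chi$ has no factor below level $j-3$. In its factors of levels $j-3\le j'<j$, replace $\delta_{j'}$ by 1. This can only decrease $\chi$, and Lemma 6(b) then applies with $h=C\langle y\rangle^{-3/2}\varphi_{>j}$. The replacement matters only on the event that one of these $\delta_{j'}(y)$ is less than 1. By Lemma 2(b), that event has $\mu^i$-probability at most $\varepsilon_{\max\{j-2,0\}}$, and Lemma 6(a) bounds its contribution.

In both cases $h\le\rho_{j+6}w\varphi$, and the variable $Z$ of Lemma 6(b) satisfies $Z^2\le C\langle y\rangle^{-3}\chi^2e_y$. After integration and summation, the three kinds of error are bounded as follows.

- The terms in $\nu(h)$ contribute at most $C\sum_j\varepsilon_{\max\{j-2,0\}}\rho_{j+6}\,z^C(\mathcal J+1)=o(1)(\mathcal J+1)$, by (11).
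- The terms in $\nu(Z^2)$ contribute $o(1)\mathcal J$, by (9), since $\sum_j\rho_{j+2}^{1/4-2/5}=o(1)$.
- The Dirichlet terms contribute at most $C\sum_j\rho_{j+2}^{-1/4}T_{j+1}\rho_{j+1}^dD=o(1)D$.

By (11), the term $\varphi\nabla v:p$ also contributes $o(1)(\mathcal J+1)$. So (12) becomes
$$-\int_{B(0,R)}\nu(\varphi\nabla v:S)\le C\sqrt z\,D+o(1)(\mathcal J+1). \tag{13}$$

*Step 5: tension.* We have $\nabla v=w\{I-\frac52\,y\otimes y/\langle y\rangle^2\}$. Thus $\nabla v\le wI$ and $\frac32w\le\operatorname{div}v\le dw$, which gives
$$-\nabla v:S\ge w\big\{\tfrac12\operatorname{gap}-(\operatorname{tr}M-\operatorname{gap})-C\operatorname{vac}\big\}.$$
Apply Lemmas 4 and 5 with $h=\varphi(y)$. Together with (13), they yield
$$\int_{B(0,R)}w\,\nu(\varphi\operatorname{gap})\le2\eta\mathcal J+Cz^{2/3}D+o(1)(\mathcal J+1).$$
The first bound of Lemma 5, with (10) and (11), yields
$$\mathcal J\le C\int_{B(0,R)}w\,\nu(\varphi\operatorname{gap})+CD+o(1)(\mathcal J+1).$$
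Fix $\eta$ small in terms of $d$ and $q$. We conclude that
$$\mathcal J\le Cz^{2/3}D+o(1). \tag{14}$$

*Step 6: the cell at the origin.* If this cell is not full, then $B(0,1)\subset\mathcal D$, and $\int_{B(0,R)}w\varphi1_{\mathcal D}\ge c$.

Suppose instead that it is full of a foreign colour. Let $\Gamma$ be the outer boundary of the halo component containing the origin. By Lemma 1(b), $\Gamma\subset B(0,R-1)$ except with $\nu$-probability $\exp(2\rho_{J+1}-czR)=o(1)$.

We claim that $\delta_j=0$ on the 2-neighbourhood of $\Gamma$ whenever $\rho_{j+1}\le\operatorname{diam}\Gamma$. By induction, the points of $\mathcal B_0$ in this neighbourhood belong to $\mathcal B_j$. Given $y$ in the neighbourhood, connectedness provides points of $\Gamma$ at distances $110n\rho_j$ from $y$, for $1\le n\le3\rho_j$. Points of $\mathcal B_j$ within distance 2 of these show that $\delta_j(y)=0$.

Since $\operatorname{diam}\Gamma\ge|x|$ for all $x\in\Gamma$, it follows that $\varphi1_{\mathcal D}=1$ within distance 1 of $\Gamma$. Every ray from the origin meets $\Gamma$, and $d-1\ge5/2$. Polar coordinates again give $\int_{B(0,R)}w\varphi1_{\mathcal D}\ge c$.

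The cell therefore fails to be 1-full with $\nu$-probability at most $C\mathcal J+o(1)$. By (14), this proves $(H_J)$. ∎

## A.5 Extinction of disagreements

Put $T=\lceil z^{4/5}\rceil$ and $L=(\log z)^2$.

**Lemma 7.** *Assume $(H_j)$. Let $t=2nT\le\rho_{j+1}$, let $r\ge1$, and let $\mu=\mu^i_\Lambda$ with $\Lambda$ sufficiently large. There are an event $\mathcal N$ for the proposals and a set $\mathcal A$ of trajectories such that*
$$\Pr(\mathcal N)+\Pr\nolimits_\mu(\mathcal A)\le Cr^de^{-n},$$
*and the following holds. Suppose two trajectories share their proposals and lifetimes, agree initially outside $B(y,r)$, and lose their initial particles in this ball before time $t/2$. Then they agree at time $t$, unless $\mathcal N$ occurs or one of them belongs to $\mathcal A$.*

**Proof.** Norms without a subscript are in $L^2(\mu)$. Put $N=\rho_{j+1}$.

*A smoothing estimate.* Fix a cell, let $n_i$ be its number of particles of colour $i$, and set $\Phi=[2-3n_i/m]_0^1$. For local $u$ with $0\le u\le1$, let $f_s=e^{sL\Phi/T}P_su$ for $0\le s\le T$.

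A move changes $\Phi$ by at most $3/m$. Moves that change it have total rate at most $Cz$ and join configurations with $n_i<m$. Therefore
$$\begin{aligned}\frac12\frac d{ds}\|f_s\|^2&=\frac LT\mu(\Phi f_s^2)-\mathcal E\big(e^{sL\Phi/T}f_s,\,e^{-sL\Phi/T}f_s\big)\\&\le\Big(\frac LT+\frac{CL^2}z\Big)\mu(f_s^2\,1\{n_i<m\})-\mathcal E(f_s).\end{aligned}$$
The coefficient is at most $2L/T\le z^{-3/4}$. Whenever $\|f_s\|\ge e^{L-N}$, statement $(H_j)$ bounds the right side by $L\|f_s\|^2/(4T)$. It follows that
$$\|1\{\Phi=1\}P_Tu\|\le e^{-3L/4}\max\{\|u\|,e^{L-N}\}. \tag{15}$$

*Foreign births.* Divide time into *windows* of length $T$, and space-time into *boxes* of spatial side $z^2$ and duration one window.

Suppose a foreign particle is accepted in a cell during $[s,s+1]$. Then either $\Phi=1$ at time $s$, or more than $m/3$ given particles all die within unit time. The kernel of the second event is dominated by $P_1$ and has mass at most $e^{-cz}$. Its $L^2$ norm is thus at most $e^{-cz/2}$.

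Consider the stationary trajectory restricted to a past event, and let $u\le1$ be its density one window before a given box. Sum (15) and the preceding bound over the at most $z^C$ cells and integer times of the box. Requiring a foreign birth in the box then leaves a density of norm at most $e^{-L/2}\max\{\|u\|,e^{L-N}\}$.

Since $nL/2+L\le N$, we may iterate. Any $n'\le n$ boxes, in distinct and pairwise non-adjacent windows of $[t/2,t]$, all contain foreign births with probability at most $e^{-Ln'/2}$.

*The exceptional events.* An *animal* is a connected set of at most $C_1n$ boxes, one of which meets $B(y,r)\times\{0\}$. There are at most $Cr^dC^n$ animals. Choose $C_1$ so that the space-time path over $[0,t]$ of any lineage from this ball with at most $nz^2$ steps lies in an animal.

Let $\mathcal A$ be the set of trajectories for which some animal has at least $n/8$ boxes with foreign births, in distinct and pairwise non-adjacent windows of $[t/2,t]$. Then $\Pr_\mu(\mathcal A)\le Cr^dC^ne^{-Ln/16}$.

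Call a proposal *long* if its lifetime is at least $T/3$. Let $Y$ be the total lifetime of the long proposals born in a given animal. Then
$$Ee^{Y/2}\le\exp(nz^Ce^{-T/6})\le e^n.$$
Let $\mathcal N$ be the event that $Y\ge nT/14$ for some animal, or that some lineage from the ball takes more than $nz^2$ steps by time $t$. By Markov's inequality and (1), $\Pr(\mathcal N)\le Cr^de^{-n}$.

*Tracing a disagreement.* A proposal accepted by exactly one trajectory was blocked by a particle of a different colour, present only in the other. A disagreement at time $t$ therefore gives a lineage from $B(y,r)\times\{0\}$ to time $t$. Consecutive members have different colours, and each member is present in one of the trajectories.

A long proposal with lifetime $\ell$ meets at most $7\ell/T$ windows. Off $\mathcal N$, at least $n/2$ windows of $[t/2,t]$ therefore meet no long member of the lineage. Each such window contains two consecutive births of the lineage, and at least one of them is foreign. Choosing one of the two trajectories and one parity of windows gives $n/8$ boxes as required. ∎

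## A.6 The coupling statement

**Theorem 2.** *Statement $(G_0)$ holds. For every $j\ge0$, the statements $(G_j)$ and $(H_j)$ imply $(G_{j+1})$.*

**Proof.** *The base case.* Choose a small constant $c_1$ and divide $[0,T_0]$ into intervals of length $c_1$. With probability at least $1-z^Ce^{-cz}$, the following hold in every cell contained in $B(y,\rho_0)$:

- fewer than $m$ cloud particles die before time $c_1$;
- all cloud particles die before time $T_0$;
- in each interval, each colour has a proposal with lifetime greater than $2c_1$.

Consider a trajectory that starts 0-pure of colour $i$. By induction on $n$, during the $n$th interval every cell within distance $\rho_0-3n$ of $y$ contains a particle of colour $i$. Indeed, this property excludes other colours, so all proposals of colour $i$ in a slightly smaller ball are accepted. At time $T_0$, the configuration in $B(y,\rho_0/2)$ therefore consists exactly of the living proposals of colour $i$. This proves $(G_0)$.

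*The induction step.* Write $\rho=\rho_{j+1}$ and fix a colour $i$. Let $\xi$ be the stationary sampler for $\mu=\mu^i_\Lambda$, with $\Lambda$ large and $\xi_0$ realized inside the cloud. It suffices to show that, except with probability $\varepsilon_{j+1}/q$, every trajectory $\omega$ driven in $B(y,\rho)$ and initially $(j+1)$-pure of colour $i$ agrees with $\xi$ in $B(y,\rho/2)$ at time $T_{j+1}$.

We discard three events.

1. The configuration $\xi_0$ is not $(j+1)$-pure of colour $i$ at $y$. The proof of Lemma 2(c) bounds this probability by $o(\varepsilon_{j+1})$.
2. Some cloud particle in $B(y,\rho)$ survives to time $T_j$. This has probability at most $Cz\rho^de^{-T_j}$.
3. The event $\mathcal G_j(y')$ fails at $\rho_j$ points $y'\in\mathbb Z^d\cap B(y,0.9\rho)$ with mutual distances greater than $2\rho_j$. Such events are independent, so this has probability at most $(C\rho^d\varepsilon_j)^{\rho_j}\le e^{-\rho_j}$.

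On the remaining event, apply $\mathcal G_j(y')$ at every lattice point where it holds and both initial configurations are $j$-pure of colour $i$. At time $T_j$, the trajectories then agree in $B(y,0.8\rho)$ outside a union of at most $\rho_j^{4d}$ lattice unit cubes. These cubes miss some spherical shell of thickness 3 between the radii $0.7\rho$ and $0.8\rho$. Let $W$ be the union of the cubes inside that shell.

Let $\sigma$ equal $\omega_{T_j}$ on $W$ and $\xi_{T_j}$ elsewhere. It is admissible, it agrees with $\omega_{T_j}$ on $B(y,0.7\rho)$, and its particles in $W$ are living proposals.

We apply Lemma 7 from time $T_j$, with $r=\rho$ and $n=\lfloor T_{j+1}/(4T)\rfloor\ge\rho_j^{20d}$, to all possible $\sigma$ at once. Let $G(\sigma)=\Pr_\sigma(\mathcal A)$, with $G=0$ on inadmissible configurations. Then $\mu(G)\le C\rho^de^{-n}$.

Fix $W$. Let $\lambda$ be $e^{qz|W|}$ times the law of $q$ independent Poisson processes of intensity $z$ on $W$. Given $\xi_{T_j}$ outside $W$, its law inside is $\lambda$ restricted to admissible configurations, divided by a number in $[1,e^{qz|W|}]$. Given the history of $\xi$, the proposals it rejected form a Poisson process on the blocked part of space-time. Those still alive are therefore dominated by independent Poisson processes of intensity $z$.

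Sum over all $\sigma$ that equal $\xi_{T_j}$ outside $W$ and consist of living proposals inside. Mecke's formula and Cauchy–Schwarz give
$$E\sum_\sigma G(\sigma)\le e^{qz|W|}\,E\int2^{|\sigma'|}\,G\big(\xi_{T_j}|_{W^c}\cup\sigma'\big)\,\lambda(d\sigma')\le e^{Cz|W|}\mu(G)^{1/2}.$$
There are at most $\exp(\rho_j^{5d})$ choices of $W$, and $z|W|\le\rho_j^{5d}$. Hence, except with probability $e^{-n/4}$, no trajectory started from such a $\sigma$ belongs to $\mathcal A$. This includes $\xi$ itself.

Also discard $\mathcal N$, and the event that a proposal in $B(y,\rho)$ alive at time $T_j$ survives a further time $nT$. By Lemma 7, every trajectory started from such a $\sigma$ then agrees with $\xi$ at time $T_{j+1}$.

Finally, a difference between $\omega$ and the trajectory from $\sigma$ can reach $B(y,\rho/2)$ by that time only along a lineage of at least $\rho/10$ proposals in $B(y,\rho)$. By (1), this has probability at most $C\rho^de^{-\rho/10}$. All discarded events together have probability $o(\varepsilon_{j+1})$, which proves $(G_{j+1})$. ∎

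## A.7 Proofs of Results 1 and 2

The lower bound on $z$ required in Theorems 1 and 2 does not depend on the level. Result 2 therefore follows by induction.

For Result 1, let $f$ be bounded and local, and let $n\ge3$ be so large that $f$ is determined in $B(0,n)$. Put $t=2nT$, choose $j$ with $\rho_{j+1}\ge t$, and take $\mu=\mu^i_\Lambda$ with $\Lambda$ large.

Let $(\omega,\omega')$ be independent samples from $\mu$, and let $(\tilde\omega,\tilde\omega')$ be their image under the map of Lemma 1(c) with $r=n$. Except with probability $e^{-czn}$, we have $f(\omega)=f(\tilde\omega')$, and the latter is independent of $\tilde\omega$. Thus
$$|\operatorname{Cov}_\mu(f,P_tf)|\le2\|f\|_\infty\,E|P_tf(\omega)-P_tf(\tilde\omega)|+2\|f\|_\infty^2e^{-czn}.$$

Both $\omega$ and $\tilde\omega$ have law $\mu$, and they agree outside $B(0,4n)$. Their particles in this ball all die before time $t/2$, except with probability $Czn^de^{-nT}$. Lemma 7 gives
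$$|\operatorname{Cov}_\mu(f,P_{2nT}f)|\le C\|f\|_\infty^2\,n^de^{-n}.$$
Let $\Lambda\uparrow\mathbb R^d$ with $n$ fixed. By (1) and Lemma 1(c), the same bound holds for $\mu^i$ and the infinite-volume sampler.

This covariance is the Laplace transform, at $2nT$, of the spectral measure of $f-\mu^i(f)$ for the negative generator. Since the bound holds for all large $n$, that measure is supported in $[1/(2T),\infty)$. Bounded local functions are dense in $L^2(\mu^i)$, and $2T\le z$. The spectral gap is therefore at least $1/z$, which is Result 1. ∎
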